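\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MinVol}{MinVol}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[The curvature integral without positive scalar curvature]{An upper bound for the curvature integral\\in the absence of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Yau--Naber bound for total scalar curvature under a lower Ricci bound was recently shown to fail on the $3$-sphere.
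We show that it holds on every closed manifold that carries no metric of positive scalar curvature.
Collapse is allowed, and the bound is explicit and proportional to the volume.
As an application, a spin manifold with $\hat A\neq0$, bounded diameter, sectional curvature bounded below, and almost nonnegative scalar curvature cannot collapse and admits a Ricci-flat metric.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Main results}\label{sec:main}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge3$.
We write $\Sc^\pm$ for the positive and negative parts of its scalar curvature.

\begin{thm}\label{thm:main}
Suppose $M$ has $\Ric\ge-(n-1)$ and diameter $\le D$.
If $M$ admits no metric of positive scalar curvature, then
\[\int_M\Sc^+\le e^{nD}\int_M\Sc^-.\]
In particular, $\int_M\Sc\le n(n-1)(e^{nD}-1)\vol M$ and $\int_M|\Ric|\le C(n,D)\vol M$.
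\end{thm}

Petrunin \cite{Pet} bounded $\int_M\Sc$ from above in terms of the diameter and a lower bound on sectional curvature.
Fujioka \cite{F} proved the counterpart for an upper curvature bound.
Whether a lower Ricci bound suffices in Petrunin's theorem is the local form, conjectured by Naber \cite[3.5]{Na}, of a problem of Yau \cite[Problem 9]{Y}.
It does suffice for noncollapsed K\"ahler manifolds, by Jiang--Liu \cite{JL}.
In the presence of collapse, counterexamples were found by Hao--Zhu \cite{HZ}, Xu \cite{Xu}, and Cheng \cite{Cheng}.

\begin{thm}[Xu \cite{Xu}]
There are metrics on $S^3$ with positive Ricci curvature and diameter $<1/2$ whose volume tends to zero and whose total scalar curvature tends to infinity.
\end{thm}

These examples leave open on which manifolds the bound survives collapse.
Theorem \ref{thm:main} settles this for all manifolds without positive scalar curvature.
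It covers tori, hyperbolic manifolds, and the K3 surface, which is simply connected and does collapse under its hypotheses \cite{GW}.
It gives no information on manifolds that admit positive scalar curvature.

We prove a sharper statement that involves no diameter.
Let $\sigma(M)$ be the Yamabe invariant, which is $\le0$ exactly when $M$ admits no metric of positive scalar curvature, and put
\[s(M):=\sigma(M)(\vol M)^{-2/n}.\]

\begin{thm}\label{thm:wt}
If $\Ric\ge-(n-1)$ and $\sigma(M)\le0$, then there is an $n$-Lipschitz function $\varphi$ on $M$ such that
\[\int_Me^\varphi\,(\Sc-s(M))\le0.\]
\end{thm}

This can be read as a substitute for the Gauss--Bonnet formula on surfaces of positive genus.
Since $\varphi$ oscillates by at most $nD$ and $s(M)\le0$, it gives
\begin{equation}\label{eq:pm}
\int_M\Sc^+\le\int_M(\Sc-s(M))^+\le e^{nD}\int_M(\Sc-s(M))^-\le e^{nD}\int_M\Sc^-.
\end{equation}
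Theorem \ref{thm:main} follows, because $\Ric+(n-1)g$ is nonnegative with trace $\Sc+n(n-1)$.

Our application is a pinching theorem.
When $\sigma(M)\le0$, a metric with $\Sc\ge s(M)$ is necessarily Einstein.
This rigidity turns out to be stable under a one-sided curvature bound.
Let $\MinVol(M)$ be the infimum of the volumes of metrics on $M$ with sectional curvature in $[-1,1]$.

\begin{thm}\label{thm:ein}
For any $n$, $D$, and $v>0$ there is $\varepsilon>0$ with the following property.
Suppose $\sigma(M)\le0$ and $\MinVol(M)\ge v$.
If $M$ has sectional curvature $\ge-1$, diameter $\le D$, and
\[\fint_M(\Sc-s(M))^-\le\varepsilon,\]
then $M$ admits an Einstein metric that realizes $\sigma(M)$.
Moreover, $\vol M\ge v_0(n,D,v)>0$, and only finitely many diffeomorphism types occur.
\end{thm}

\begin{cor}\label{cor:spin}
For any $n$ and $D$ there are $\varepsilon,v_0>0$ with the following property.
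Let $M$ be spin with $\hat A(M)\neq0$, sectional curvature $\ge-1$, diameter $\le D$, and $\fint_M\Sc^-\le\varepsilon$.
Then $\vol M\ge v_0$, and $M$ admits a Ricci-flat metric with a nonzero parallel spinor.
\end{cor}

The closest earlier result is due to Kapovitch--Lott \cite{KL}.
They obtained a Ricci-flat metric from $\hat A\neq0$ and almost nonnegative scalar curvature in dimension four, assuming a two-sided Ricci bound and a lower volume bound.
Corollary \ref{cor:spin} needs a lower sectional bound instead, but it holds in every dimension and assumes neither an upper curvature bound nor a volume bound.

Lott \cite[Question 2]{Lo} asked whether $\hat A$ vanishes for spin manifolds that collapse with bounded diameter and curvature bounded below.
The corollary answers this when the scalar curvature is almost nonnegative.
We do not settle his question in general.

\subsection{Analogies and differences}\label{sec:ad}

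We borrow the central computation of \cite[\S4, Step 2]{F} and \cite[4.5]{Pet}.
The Gauss formula compares the scalar curvatures of a hypersurface $L$ and of the ambient space.
Their difference consists of the normal Ricci curvature and the quantity $G=\sum_{i\neq j}\kappa_i\kappa_j$ formed from the principal curvatures.
A Bochner-type formula shows that the integrals of these two terms agree up to an integral of the mean curvature.
Convexity of $L$ provides the signs needed to conclude.

In those papers $L$ is a level set inside $M$, and its intrinsic curvature is controlled by induction on dimension.
We make two changes.
\begin{enumerate}
\item We go up one dimension instead of down.
Our $L$ is a spacelike graph in the Lorentzian cone over $M$.
It is diffeomorphic to $M$, so the hypothesis $\sigma(M)\le0$ replaces the induction.
Being spacelike, it is automatically Lipschitz.
\item A Ricci bound provides no convex level sets, so we prescribe $G>0$ by solving an elliptic equation.
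The solution exists by a theorem of Gerhardt \cite{Ge}.
We choose $G$ so that the scalar curvature of $L$ is evened out.
\end{enumerate}

It is instructive to compare this with the conformal method.
The first eigenfunction of the conformal Laplacian also gives a weight for which the integral of $\Sc$ is nonpositive.
However, that weight can be arbitrarily small where the curvature concentrates, for instance along a sharp edge of codimension two.
The point of Theorem \ref{thm:wt} is that $e^\varphi$ cannot degenerate in this way.

For Theorem \ref{thm:ein}, inequality \eqref{eq:pm} and the lower sectional bound make the whole curvature tensor small in $L^1$ on every ball of a fixed small scale.
By counting geodesics of index $0$ and $1$, we show that $M$ then has almost Euclidean local covers.
These allow us to smooth the metric, exclude collapse, and run the Ricci flow.

\begin{rem}
The Ricci bound in Theorem \ref{thm:main} is needed.
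Attach to a flat torus a capped round cylinder of length $1$ and radius $r$, using a fixed neck scaled by $r$.
Then $\int\Sc^-=O(r^{n-2})$, whereas $\int\Sc^+$ is of order $r^{n-3}$.
The weight in Theorem \ref{thm:wt} is also needed, since every nonconstant conformal change of a flat torus has positive total scalar curvature.
Nilmanifolds other than tori show that the hypothesis on $\MinVol$ cannot be dropped from Theorem \ref{thm:ein}.
\end{rem}

\step{Organization}
Section \ref{sec:pre} contains the integral formulas and Gerhardt's theorem.
Theorem \ref{thm:wt} is proved in Section \ref{sec:prf}.
In Section \ref{sec:cov} we construct the local covers, and in Section \ref{sec:ein} we prove Theorem \ref{thm:ein} and Corollary \ref{cor:spin}.
Two auxiliary proofs are deferred to Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Sectional curvature is denoted by $K$, distance by $|xy|$, and open balls by $B(x,r)$.
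Integrals are taken with respect to the Riemannian measure of the indicated domain, and $\fint$ is the average.
The volume of the Euclidean unit ball is $\omega_n$.

If $\sigma(M)\le0$, then every metric on $M$ satisfies
\begin{equation}\label{eq:yam}
\int_M(\Sc^-)^{n/2}\ge|\sigma(M)|^{n/2}.
\end{equation}
Indeed, by H\"older's inequality its Yamabe constant is at least $-\|\Sc^-\|_{n/2}$.

\subsection{Bochner formula in the Lorentzian cone}\label{sec:boc}

Let $g$ be the metric of $M$ and put
\[\bar M=(0,\infty)\times M,\qquad\bar g=-dt^2+t^2g.\]
The field $X=t\partial_t$ satisfies $\bar\nabla X=\mathrm{id}$.
The warped product formulas give
\begin{equation}\label{eq:cone}
\overline{\Ric}(X,\cdot)=0,\quad\overline{\Ric}|_{TM}=\Ric+(n-1)g,\quad\overline{\Sc}=t^{-2}(\Sc+n(n-1)).
\end{equation}

Let $L=\{t=u(x)\}$ be the graph of a smooth positive function on $M$.
It is spacelike if and only if $|d\log u|_g<1$, which we assume.
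We denote
\begin{itemize}
\item by $N$ its unit normal in the direction of increasing $t$;
\item by $W=-\langle N,\partial_t\rangle=(1-|d\log u|_g^2)^{-1/2}\ge1$ its tilt;
\item by $S(v)=\bar\nabla_vN$ its shape operator;
\item by $H=\tr S$ its mean curvature, and we put $G=H^2-|S|^2$.
\end{itemize}
The $TM$-component of $N$ has squared $g$-length $u^{-2}(W^2-1)$, and
\begin{equation}\label{eq:vol}
d\vol_L=u^nW^{-1}d\vol_M.
\end{equation}
Since $N$ is timelike, the Gauss formula reads
\begin{equation}\label{eq:gau}
\Sc_L=\overline{\Sc}+2\overline{\Ric}(N,N)-G.
\end{equation}

The next identities are of Minkowski type (cf.\ \cite{ABC}).
The second one is our version of the Bochner formula of \cite[2.2]{Pet}.

\begin{lem}\label{lem:boc}
We have
\begin{gather}
\int_LWH=\int_Lu^{-1}(n-1+W^2),\label{eq:min}\\
\int_LuW\left(G-\overline{\Ric}(N,N)\right)=(n-1)\int_LH.\label{eq:boc}
\end{gather}
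\end{lem}

\begin{proof}
In this proof $\nabla$ and $\di$ refer to $L$.
The tangential part of $X$ is
\[Y=X-uWN=-u\nabla u.\]
It satisfies $|Y|^2=u^2(W^2-1)$ and $\nabla Y=\mathrm{id}-uWS$.
Hence
\[\di(u^{-1}Y)=u^{-1}(n+W^2-1)-WH,\]
which integrates to \eqref{eq:min}.

The traced Codazzi equation and \eqref{eq:cone} give
\[\langle\nabla H-\di S,Y\rangle=-\overline{\Ric}(Y,N)=uW\,\overline{\Ric}(N,N).\]
Therefore
\[\di(HY-SY)=(n-1)H-uWG+uW\,\overline{\Ric}(N,N),\]
which integrates to \eqref{eq:boc}.
\end{proof}

\subsection{Prescribing $G$}

We use the following special case of \cite[Theorem 0.2]{Ge}.

\begin{thm}[Gerhardt]\label{thm:ger}
Let $0<t_1<t_2$.
On $[t_1,t_2]\times M$, let $f_0$ be a smooth positive function and $q$ a smooth field of nonnegative quadratic forms.
Put $f(z,\nu)=f_0(z)+q_z(\nu,\nu)$, and assume
\[t^2f(z,\partial_t)\le n(n-1)\ \text{ on }\{t=t_1\},\qquad t^2f(z,\partial_t)\ge n(n-1)\ \text{ on }\{t=t_2\}.\]
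Then there is a smooth spacelike graph $L\subset[t_1,t_2]\times M$ with $H>0$ and $G=f(z,N)$.
\end{thm}

We check that this matches the hypotheses of \cite{Ge}, where the curvature function is $G/2$.
The cone is globally hyperbolic with compact Cauchy hypersurface $M$.
Gerhardt uses the past-directed normal, so we declare $\partial_t$ to be past-directed.
The slices $\{t=\mathrm{const}\}$ have $S=t^{-1}\mathrm{id}$.
Thus $\{t=t_1\}$ is an upper barrier in his sense, and $\{t=t_2\}$ is a lower barrier lying in its past.

His conditions (0.3)--(0.5) require $f$ to have a positive lower bound, and its first derivatives in $z$ and in $\nu$ to grow at most quadratically and linearly in $\nu$, respectively.
They hold for our $f$.
He also requires a strictly convex function, and $1/t$ has positive definite Hessian $2t^{-3}dt^2+t^{-1}g$.
His solution is a $C^{4,\alpha}$ graph with $H,G>0$, so it is smooth by elliptic regularity.
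We will use only its existence, and none of the estimates in \cite{Ge}.

\section{Proof of Theorem \ref{thm:wt}}\label{sec:prf}

Multiply all distances by $n/(n-1)$.
The rescaled metric, still called $g$, satisfies
\begin{equation}\label{eq:ric}
\Ric+(n-1)g\ge\frac{(n-1)(2n-1)}{n^2}\,g\ge\frac14g.
\end{equation}
Since $\Sc$ and $s=s(M)$ scale in the same way, it suffices to find an $(n-1)$-Lipschitz function $\varphi$ for this metric.

\begin{prop}\label{prop:ineq}
Assume \eqref{eq:ric}.
Then every spacelike graph $L=\{t=u\}$ with $H\ge0$ satisfies
\[\int_Mu^{n-1}\Sc\le\int_Mu^{n+1}\Sc_L.\]
\end{prop}

\begin{proof}
Eliminate $G$ between \eqref{eq:gau} and \eqref{eq:boc}.
By \eqref{eq:cone} and \eqref{eq:vol}, the result is
\begin{equation}\label{eq:id}
\int_Mu^{n-1}(\Sc-u^2\Sc_L)=(n-1)\int_LH-\int_Mu^{n-1}\left(n(n-1)+u^2\,\overline{\Ric}(N,N)\right).
\end{equation}
Since $H\ge0$ and $W\ge1$, formula \eqref{eq:min} gives
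\[\int_LH\le\int_LWH=\int_Mu^{n-1}\,\frac{n-1+W^2}W.\]
Also $u^2\,\overline{\Ric}(N,N)\ge(W^2-1)/4$ by \eqref{eq:ric}.
So the right-hand side of \eqref{eq:id} is at most
\[\int_Mu^{n-1}(W-1)\left(\frac{(n-1)(W-n+1)}W-\frac{W+1}4\right).\]
This is nonpositive, because $4(n-1)(W-n+1)\le W^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wt}]
\step{Step 1}
We choose the hypersurface.
Take $s'\in(s,1/4)$, with $s'<0$ if $s<0$.
By \eqref{eq:ric}, the function
\[P:=\Sc+n(n-1)-s'\]
is positive on $M$, and $\overline{\Ric}$ is a nonnegative form.
For $\beta>0$ put
\[f((t,x),\nu)=t^{\beta-2}P(x)+2\overline{\Ric}(\nu,\nu).\]
Then $t^2f((t,x),\partial_t)=t^\beta P(x)$, so Theorem \ref{thm:ger} applies with $t_1$ small and $t_2$ large.
Let $L=\{t=u\}$ be the resulting graph.
By \eqref{eq:gau},
\begin{equation}\label{eq:scl}
u^2\Sc_L=s'+(1-u^\beta)P.
\end{equation}

\step{Step 2}
We show that $\max u>1$.
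Otherwise $\Sc_L\ge u^{-2}s'$ everywhere.
If $s=0$, then $L$ has positive scalar curvature.
If $s<0$, then \eqref{eq:vol} gives
\[\int_L(\Sc_L^-)^{n/2}\le|s'|^{n/2}\vol M<|\sigma(M)|^{n/2}.\]
Both are impossible, since $L$ is diffeomorphic to $M$ (see \eqref{eq:yam}).

\step{Step 3}
Let $d$ be the diameter of $M$.
Since $\log u$ is $1$-Lipschitz, Step 2 gives $u\ge e^{-d}$.
Proposition \ref{prop:ineq} and \eqref{eq:scl} now yield
\[\int_Mu^{n-1}\Sc\le\left(s'+(1-e^{-\beta d})\max P\right)\int_Mu^{n-1}.\]
We may replace $u^{n-1}$ here by $e^\varphi$, where $\varphi=(n-1)\log(u/\max u)$.
These functions are $(n-1)$-Lipschitz with maximum $0$.
Letting $\beta\to0$ and $s'\to s$, and passing to a uniformly convergent subsequence, we obtain the theorem.
\end{proof}

\section{Local covers}\label{sec:cov}

We call $M$ \textit{$\eta$-flat in the mean} if
\[K\ge-\eta,\qquad\fint_{B(x,1)}\Sc^+\le\eta\quad\text{for all }x\in M.\]
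The first condition implies $|\Rm|\le C(n)(\Sc^++\eta)$.
Note that $M$ may be collapsed, and its conjugate radius may be arbitrarily small.

\begin{thm}\label{thm:sm}
For any $n$ and $\delta>0$ there is $\eta>0$ such that, if $M$ is $\eta$-flat in the mean, then there is a $(1+\delta)$-bi-Lipschitz $C^1$-diffeomorphism from $M$ onto a smooth Riemannian manifold with $|K|\le\delta$.
\end{thm}

The geometric content of this theorem is Proposition \ref{prop:cov} below.
The remaining smoothing argument is given in Section \ref{sec:app}.

\subsection{Counting geodesics}

For $v\in TM$, let $\gamma_v(t)=\exp(tv)$ for $0\le t\le1$.
Let $R_v(t)$ be the Jacobi operator $\Rm(\cdot,\gamma_v')\gamma_v'$, written in a parallel frame.
Let $J(v)$ be the determinant of the differential of $\exp$ at $v$ in this frame.
Put
\[\varrho(v)=\int_0^1\tr|R_v(t)|\,dt.\]

\begin{lem}\label{lem:jac}
Suppose $K\ge-\eta$.
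\begin{enumerate}
\item If $\varrho(v)<1$, then $\gamma_v$ has index $0$ and $J(v)\ge1-\varrho(v)$.
\item If $\gamma_v$ has index $1$, then $|J(v)|\le e^{n\eta|v|^2}\varrho(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Equip $H^1_0([0,1],\mathbb R^n)$ with the squared norm $\int|Y'|^2$.
The index form of $\gamma_v$ corresponds to the operator $1-\mathcal K$, where $\langle\mathcal KY,Y\rangle=\int\langle R_vY,Y\rangle$.
Splitting $R_v$ into its positive and negative parts gives $\mathcal K=\mathcal K^+-\mathcal K^-$, where $\mathcal K^\pm\ge0$ and
\[\tr\mathcal K^\pm=\int_0^1t(1-t)\tr R_v^\pm\,dt.\]
Let $\mu_i$ be the eigenvalues of $\mathcal K$.
By the min-max principle, the positive ones have sum at most $\varrho(v)$, and the negative ones have sum at least $-n\eta|v|^2$.
The index is the number of $\mu_i>1$.
The Gelfand--Yaglom formula (see Section \ref{sec:det}) states that
\begin{equation}\label{eq:gy}
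J(v)=\prod_i(1-\mu_i).
\end{equation}
This gives (1).
In case (2), the factor with $\mu_i>1$ has absolute value at most $\varrho(v)$.
The factors with $0\le\mu_i\le1$ lie in $[0,1]$, and the others have product at most $e^{n\eta|v|^2}$.
\end{proof}

Paths are piecewise smooth, and $\bar\gamma$ denotes the reverse of $\gamma$.
We write $\gamma\sim_r\gamma'$ if the two paths are homotopic, with fixed endpoints, through paths of length $<r$.
This is Gromov's short homotopy \cite{BK}.
By approximation with broken geodesics, its classes are the components of the set of paths of energy $<r^2$.

Fix $p\in M$ and a regular value $q$ of $\exp_p$.
Let $N_i^r(q)$ be the number of geodesics from $p$ to $q$ of index $i$ and length $<r$.
Each $\sim_r$-class contains a geodesic of index $0$, namely a shortest representative.
By Morse theory \cite[\S16]{Mi}, as the energy level rises, each geodesic of index $0$ creates a new component.
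Components merge only at geodesics of index $1$, and each of these lowers their number by at most one.
Consequently:
\begin{equation}\label{eq:morse}
\parbox{0.8\textwidth}{any $m$ distinct geodesics from $p$ to $q$ of index $0$ and length $<r$ represent at least $m-N_1^r(q)$ distinct $\sim_r$-classes.}
\end{equation}
As in Berger--Bott \cite{BB}, the area formula shows that $\int_MN_i^r$ is the integral of $|J|$ over those $v\in T_pM$ for which $|v|<r$ and $\gamma_v$ has index $i$.

\subsection{Construction}

\begin{prop}\label{prop:cov}
For any $n$, $a\ge1$, and $\theta>0$ there is $\eta>0$ with the following property.
If $M$ is $\eta$-flat in the mean, then for every $x\in M$ there is a pointed Riemannian manifold $(U_x,o_x)$ with a local isometry $\pi:(U_x,o_x)\to(M,x)$ such that:
\begin{enumerate}
\item closed balls about $o_x$ of radius $<5a$ are compact;
\item $\vol B(o_x,a)\ge(1-\theta)\omega_na^n$;
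\item if $y\in B(o_x,a)$ and $x'=\pi(y)$, there is a Riemannian isometry $B(o_{x'},3a)\to B(y,3a)$ that sends $o_{x'}$ to $y$ and commutes with the projections.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1}
We choose a good base point near $x$.
Fix $0<\rho<1$ with $(a-\rho)^n\ge(1-\theta/2)a^n$.
Let $E(p)$ be the integral of $\varrho$ over the ball of radius $100a$ in $T_pM$.
The geodesic flow preserves the Liouville measure, so
\[\int_{B(x,\rho)}E\le C(n,a)\int_{B(x,101a)}|\Rm|\le C(n,a,\rho)\,\eta\vol B(x,\rho).\]
For the second inequality, cover the large ball by unit balls and use the Bishop--Gromov inequality.
Thus there is $p\in B(x,\rho)$ with $E:=E(p)\le C(n,a,\rho)\eta$.

Write $N_1=N_1^{100a}$.
For small $\eta$ and all $r\le100a$, Lemma \ref{lem:jac} gives
\begin{equation}\label{eq:count}
\int_MN_0^r\ge\omega_nr^n-E,\qquad\int_MN_1\le2E.
\end{equation}
Let $c$ be a shortest path from $p$ to $x$.

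\step{Step 2}
We show that for paths $\gamma_0,\gamma_1$ starting at $x$ and of length $<5a$,
\begin{equation}\label{eq:short}
\gamma_0\sim_{90a}\gamma_1\quad\text{implies}\quad\gamma_0\sim_{25a}\gamma_1.
\end{equation}
Assume $\gamma_0\sim_{90a}\gamma_1$.
The loop $\alpha=c\gamma_0\bar\gamma_1\bar c$ at $p$ has length $<12a$.
For every path $\gamma$ from $p$ of length $<1$ we have $\alpha\gamma\sim_{100a}\gamma$.
If $\alpha\gamma\sim_{15a}\gamma$ for one such $\gamma$, then $\alpha\sim_{16a}\alpha\gamma\bar\gamma\sim_{16a}\gamma\bar\gamma$.
So $\alpha$ contracts through loops of length $<16a$, and
\[\gamma_0\sim_{25a}\bar c\alpha c\gamma_1\sim_{25a}\gamma_1,\]
as required.

Suppose there is no such $\gamma$.
Fix a regular value $q$ of $\exp_p$.
Consider all $\sim_{15a}$-classes of the form $[\gamma]$ or $[\alpha\gamma]$, where $\gamma$ runs from $p$ to $q$ and has length $<1$.
Let $m$ be their number.
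By \eqref{eq:morse}, $m\ge N_0^1(q)-N_1(q)$.

Each of these classes is $\sim_{100a}$-equivalent to a different one, so together they form at most $m/2$ classes of $\sim_{100a}$.
Applying \eqref{eq:morse} to their shortest representatives gives $m/2\le N_1(q)$.
Therefore $N_0^1\le3N_1$ almost everywhere.
By \eqref{eq:count} this means $\omega_n\le7E$, which is false for small $\eta$.

\step{Step 3}
Let $U_x$ be the set of $\sim_{25a}$-classes of paths from $x$ of length $<5a$.
Let $\pi$ be the endpoint map and $o_x$ the class of the constant path.
As for the universal cover, a basic neighborhood of $[\gamma]$ consists of the classes $[\gamma\tau]$, where $\tau$ is a radial segment in a small convex ball about the endpoint of $\gamma$.
Attaching or cancelling $\tau$ increases the lengths in a homotopy by less than $a$.
So \eqref{eq:short} shows that
\[[\gamma\tau]=[\gamma'\tau]\quad\text{if and only if}\quad[\gamma]=[\gamma'].\]
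Hence these neighborhoods define a Hausdorff topology for which $\pi$ is a local homeomorphism.
We give $U_x$ the pulled-back metric.

Every path from $x$ of length $<5a$ lifts to a path from $o_x$ ending at its own class.
In particular, $\exp_{o_x}$ is defined on the open ball of radius $5a$, which gives (1).

If $\gamma,\gamma'$ start at $p$, have length $<a-\rho$, and satisfy $[\bar c\gamma]=[\bar c\gamma']$, then $\gamma\sim_{100a}\gamma'$.
So by \eqref{eq:morse}, almost every $q$ has at least $N_0^{a-\rho}(q)-N_1(q)$ preimages in $B(o_x,a)$.
By \eqref{eq:count},
\[\vol B(o_x,a)\ge\omega_n(a-\rho)^n-3E,\]
which gives (2) for small $\eta$.

Finally, let $y=[\beta]$, where $\beta$ has length $<a$.
The map $[\gamma]\mapsto[\beta\gamma]$ on $B(o_{x'},3a)$ is well defined by \eqref{eq:short} at $x$, and injective by \eqref{eq:short} at $x'$.
Its image is $B(y,3a)$ by path lifting.
This proves (3).
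\end{proof}

\section{Pinching}\label{sec:ein}

We use Perelman's pseudolocality theorem in the following form (\cite[10.1, 10.2]{Per}; see also \cite{KlL}).

\begin{thm}[Perelman]\label{thm:per}
There is $\delta_0=\delta_0(n)>0$ with the following property.
Suppose $\Sc\ge-r_0^{-2}$ on $M$, and every domain in every $r_0$-ball satisfies the Euclidean isoperimetric inequality up to the factor $1-\delta_0$.
Then the Ricci flow of $M$ exists up to a time $T=T(n,r_0)>0$.
For $0<t\le T$ it satisfies $|\Rm|\le C(n)/t$, and its balls of radius $\sqrt t$ have volume at least $c(n)t^{n/2}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:ein}]
\step{Step 1}
We compare $M$ with a manifold of bounded geometry.
Fix $\delta\ll\delta_0$, let $\eta<1$ be given by Theorem \ref{thm:sm}, and put $r=\sqrt\eta$.
By \eqref{eq:pm} and the Bishop--Gromov inequality,
\[\fint_{B(x,r)}\Sc^+\le C(n,D)\fint_M\Sc^+\le C(n,D)e^{nD}\varepsilon\]
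for every $x\in M$.
So for small $\varepsilon$, the rescaled manifold $r^{-1}M$ is $\eta$-flat in the mean.
Hence $M$ is $(1+\delta)$-bi-Lipschitz, by a $C^1$-diffeomorphism, to a manifold $M'$ with $|K|\le r^{-2}$.
In particular, $M$ and $M'$ are diffeomorphic.

The definition of $\MinVol$ gives $\vol M'\ge vr^n$, which bounds $\vol M$ from below.
By Cheeger \cite{Ch}, there are finitely many diffeomorphism types of $M'$, and the injectivity radius of $M'$ is uniformly bounded below.
Thus balls in $M'$ of a uniform small radius are $(1+\delta)$-bi-Lipschitz to Euclidean balls.
It follows that $M$ satisfies the hypotheses of Theorem \ref{thm:per} with $r_0=r_0(n,D,v)$.

\step{Step 2}
Suppose the remaining assertion fails.
Then there are manifolds $M_j$ satisfying the hypotheses with $\varepsilon_j\to0$, none of which admits the desired Einstein metric.
Let $g_j(t)$, $0\le t\le T$, be their Ricci flows, with volumes $V_j(t)$.
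Since the bound $\Sc\ge-n(n-1)$ is preserved, $V_j(t)$ is uniformly bounded above.

Let $s_j(t)$ solve $s_j'=2s_j^2/n$ with $s_j(0)=s(M_j)$.
By \eqref{eq:yam}, $-n(n-1)\le s_j(t)\le0$.
Put $e_j=(s_j-\Sc)^+$.
We have $(\partial_t-\Delta)\Sc=2|\Ric|^2\ge2\Sc^2/n$, and $\Sc^2\ge s_j^2$ wherever $e_j>0$.
So $e_j$ is a weak subsolution of the heat equation, and
\[\frac d{dt}\int e_j\le-\int\Sc\cdot e_j\le n(n-1)\int e_j.\]
Therefore $\int e_j\to0$ uniformly on $[0,T]$.
Moreover,
\begin{equation}\label{eq:mono}
\frac d{dt}\left(|s_j|^{n/2}V_j\right)=|s_j|^{n/2}\int(s_j-\Sc)\le|s_j|^{n/2}\int e_j,
\end{equation}
and the initial value of $|s_j|^{n/2}V_j$ is $|\sigma(M_j)|^{n/2}$.

\step{Step 3}
By Theorem \ref{thm:per}, Shi's derivative estimates, and the upper volume bound, a subsequence of $(M_j,g_j(T))$ converges smoothly to a closed manifold $(M,h)$ (see \cite{Ha}).
We may assume that every $M_j$ is diffeomorphic to $M$, and that $s_j(T)\to s_\infty\le0$.
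By Step 2,
\begin{equation}\label{eq:lim}
\Sc_h\ge s_\infty,\qquad|s_\infty|^{n/2}\vol(M,h)\le|\sigma(M)|^{n/2}.
\end{equation}

Run the Ricci flow from $h$, and let $s(t)$ solve the above ODE with $s(0)=s_\infty$.
Unless $\Ric_h=(s_\infty/n)h$, the strong maximum principle gives $\Sc>s(t)$ for small $t>0$.
If $s_\infty=0$, this contradicts $\sigma(M)\le0$.
If $s_\infty<0$, then \eqref{eq:lim} and the computation \eqref{eq:mono} give $\int(\Sc^-)^{n/2}<|\sigma(M)|^{n/2}$, contradicting \eqref{eq:yam}.

Thus $h$ is Einstein, and it realizes $\sigma(M)$ by \eqref{eq:yam} and \eqref{eq:lim}.
This contradicts the choice of $M_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spin}]
The Lichnerowicz theorem gives $\sigma(M)\le0$.
Since $\hat A(M)$ is a nonzero integer, Chern--Weil theory gives $\MinVol(M)\ge v(n)>0$.
As $(\Sc-s(M))^-\le\Sc^-$, Theorem \ref{thm:ein} applies.

By \eqref{eq:yam}, $|\sigma(M)|^{n/2}\le C(n,D)\varepsilon$.
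Only finitely many diffeomorphism types occur, so after decreasing $\varepsilon$ we have $\sigma(M)=0$.
The Einstein metric is then Ricci-flat.
It has a nonzero harmonic spinor because $\hat A(M)\neq0$, and this spinor is parallel by the Lichnerowicz formula.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{The determinant formula}\label{sec:det}

Formula \eqref{eq:gy} is classical (see \cite{LS}), and we recall a short proof.
On the space $\mathcal H=\{Y\in H^1([0,1],\mathbb R^n):Y(0)=0\}$, define
\[\mathcal VY(t)=\int_0^t(t-\tau)R_v(\tau)Y(\tau)\,d\tau,\qquad\ell(Y)=\mathcal VY(1).\]
Then $\mathcal KY(t)=t\,\ell(Y)-\mathcal VY(t)$.
This formula extends $\mathcal K$ to a trace class operator on $\mathcal H$ with image in $H^1_0$, so the nonzero eigenvalues are unchanged.

The Volterra operator $\mathcal V$ differs from $-\mathcal K$ by an operator of finite rank, so it is also of trace class.
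It has no nonzero eigenvalue, so $\det(1+\mathcal V)=1$.
The Jacobi matrix $A$ with $A(0)=0$ and $A'(0)=I$ satisfies $(1+\mathcal V)A=tI$.
Hence $1-\mathcal K=(1+\mathcal V)(1-A\ell)$, and
\[\prod_i(1-\mu_i)=\det(1-\mathcal K)=\det(I-\ell(A))=\det A(1)=J(v).\]

\subsection{Smoothing}

We prove Theorem \ref{thm:sm}.
Following Gromov, we map each local cover into a Hilbert space by distance functions.
We then smooth its image by averaging tangent projections, a device used by Fefferman--Mitter--Narayanan \cite{FMN}.
Both operations commute with local isometries, so the result descends to $M$.
Below, $\varkappa>0$ is small compared with $\delta$, and the constants in $O(\varkappa)$ depend only on $n$.

\begin{proof}[Proof of Theorem \ref{thm:sm}]
\step{Step 1}
Fix a smooth nonincreasing function $\psi:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and is supported in $[0,1)$.
Let $(U,o)=(U_x,o_x)$ be as in Proposition \ref{prop:cov}, and let $10\le R\le a/10$.
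Define
\[\Phi:B(o,a/2)\to L^2(U),\qquad\Phi(y)=c_R\,\psi(|y\cdot|/R).\]
The constant $c_R$ is chosen so that the same formula on $\mathbb R^n$ defines an isometric immersion $\Phi_R$.
The map $\Phi$ is $C^1$ by dominated convergence, since cut loci have measure zero.
Let $\Pi_y$ be the orthogonal projection onto the image of $d\Phi_y$.

We claim that $R$, $a$, $\theta$, and $\eta$ can be chosen, depending only on $n$ and $\varkappa$, so that the following hold for every $x$.
\begin{enumerate}
\item For $|oy|<10$, the linear map $d\Phi_y$ is $(1+\varkappa)$-bi-Lipschitz, and
\[\|\Pi_y-\Pi_o\|<\varkappa,\qquad|(1-\Pi_o)(\Phi(y)-\Phi(o))|<\varkappa.\]
\item For $|oy|\ge10$, we have $|\Phi(y)-\Phi(o)|>5$.
\end{enumerate}

First consider $\mathbb R^n$.
The map $\Phi_R$ is unitarily equivalent to $y\mapsto R\Phi_1(y/R)$, so its second derivatives are $O(1/R)$.
The distance $|\Phi_R(y)-\Phi_R(0)|$ is nondecreasing in $|y|$, because a convolution of radially nonincreasing functions is radially nonincreasing.
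So we can fix $R$ such that (1) and (2) hold for $\Phi_R$ with $\varkappa/2$ and $6$ in place of $\varkappa$ and $5$, and such that $|\Phi_R(0)|>6$.

Now take any sequence of covers $(U_j,o_j)$ with $a_j\to\infty$, $\theta_j\to0$, and $\eta_ja_j^2\to0$.
By Proposition \ref{prop:cov} and the Bishop--Gromov inequality, balls about $o_j$ of any fixed radius have almost Euclidean volume.
Hence $(U_j,o_j)\to(\mathbb R^n,0)$, together with the volume measures \cite{Co}.

By Toponogov's theorem, angles between shortest paths converge to the Euclidean angles, as long as the paths do not shrink to points.
Thus, if $y_j\to y$, then along a subsequence we can identify $T_{y_j}U_j$ isometrically with $\mathbb R^n$ so that the following holds.
Whenever $z_j\to z\neq y$, the directions from $y_j$ to $z_j$ converge to the direction from $y$ to $z$.

It follows that all inner products among the values and first derivatives of $\Phi$ at $o_j$ and $y_j$ converge to those of $\Phi_R$.
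This proves (1), and also (2) for $|oy|\le2R$.
For $|oy|>2R$ the supports of $\Phi(y)$ and $\Phi(o)$ are disjoint, so $|\Phi(y)-\Phi(o)|\ge|\Phi(o)|>5$.
The claim follows.

\step{Step 2}
Let $\chi:L^2(U)\to[0,1]$ be a smooth radial function, with a profile fixed once and for all, that equals $1$ for $|z|\le2$ and $0$ for $|z|\ge3$.
For $z$ in the unit ball $\mathcal B$ about $\Phi(o)$, let $\nu_z$ be the probability measure proportional to $\chi(z-\Phi(y))\,d\vol(y)$.
By (2), it is supported in $B(o,10)$.
By (1), the unnormalized density equals $1$ on $B(o,1/2)$.
So the derivatives of $\nu_z$ in $z$ are bounded in total variation, in terms of $n$ and their order.
Put
\[m(z)=\int\Phi(y)\,d\nu_z(y),\qquad Q(z)=\int\Pi_y\,d\nu_z(y).\]

By (1), the maps $Q-\Pi_o$ and $(1-\Pi_o)(m-\Phi(o))$ are $O(\varkappa)$ in $C^2(\mathcal B)$, and $m-\Phi(o)$ is bounded in $C^2(\mathcal B)$.
Let $P(z)$ be the spectral projection of $Q(z)$ for the interval $(1/2,\infty)$.
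It is smooth in $z$, and $P-\Pi_o$ is also $O(\varkappa)$ in $C^2(\mathcal B)$.
Define
\[Z_x=\{z\in\mathcal B:(1-P(z))(z-m(z))=0\}.\]

The projection $1-\Pi_o$ is injective on the image of $1-P(z)$.
Applying it, we obtain an equivalent equation of the form
\[(1-\Pi_o)(z-\Phi(o))=e(z),\]
where $e$ is smooth, takes values in $\ker\Pi_o$, and is $O(\varkappa)$ in $C^2(\mathcal B)$.
By the contraction principle, near $\Phi(o)$ the set $Z_x$ is a smooth graph with $C^2$-norm $O(\varkappa)$ over a ball of radius $1/2$ in the $n$-plane $\Phi(o)+\operatorname{im}\Pi_o$.
By the Gauss equation, its sectional curvature is $O(\varkappa)$.

The nearest point projection $\operatorname{pr}$ onto $Z_x$ is smooth near $\Phi(o)$, and its differential at $\Phi(o)$ is $\Pi_o+O(\varkappa)$.
Let $\pi^{-1}$ be the local inverse of $\pi$ that sends $x$ to $o$.
Then
\[h_x=\operatorname{pr}\circ\,\Phi\circ\pi^{-1}\]
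is a $C^1$-diffeomorphism from a neighborhood of $x$ onto an open subset of $Z_x$.
Its differential at $x$ is $(1+O(\varkappa))$-bi-Lipschitz.

\step{Step 3}
It remains to check that these charts fit together.
Every $z\in Z_x$ lies in $m(z)+\operatorname{im}Q(z)$, so it is a function supported in $B(o_x,R+10)$.
Let $y$ be close to $o_x$, and put $x'=\pi(y)$.

The isometry of Proposition \ref{prop:cov}(3) preserves distances on $B(o_{x'},a)$.
It induces a unitary map $L^2(B(o_{x'},a))\to L^2(B(y,a))$ that intertwines the two maps $\Phi$.
The formulas for $m$, $Q$, and $P$ do not involve the base point.
So this unitary map identifies $Z_{x'}$ with $Z_x$ within distance $1/2$ of $\Phi(y)$, and it carries $h_{x'}$ to $h_x$ near $x'$.

The transition maps between the charts $h_x$ are therefore local isometries of smooth Riemannian manifolds.
They make the underlying space of $M$ into a smooth Riemannian manifold with $|K|=O(\varkappa)$.
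The identity map from $M$ to this manifold is a $(1+O(\varkappa))$-bi-Lipschitz $C^1$-diffeomorphism.
\end{proof}

\end{document}
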